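# Likelihood inference for sparse crossed logistic mixed models via the penalized Hessian

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the maximum likelihood estimator in logistic mixed models whose random effects are crossed and are each observed only a few times. The likelihood is then an integral whose dimension is comparable to the sample size $N$. It need not factorize, and the Laplace approximation does not apply. We prove that the exact estimator is asymptotically normal and efficient, that the observed information gives valid standard errors, and that Wilks' theorem holds. The result covers any fixed number of crossed factors with boundedly many observations per level, and it needs no balance or connectivity. With two factors, a level may carry $o(N^{1/21})$ observations. Spatial models with a latent Gaussian field are also covered. The proof regards the law of the random effects as a penalty that makes a singular Hessian positive definite, and shows that the penalized Hessian cannot concentrate a perturbation on a few coordinates.

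## 1 Introduction

Binary outcomes often have several sources of dependence, and generalized linear mixed models are the usual way to describe them (Breslow and Clayton, 1993). Their likelihood theory is well developed when the data split into independent clusters; see Jiang, Wand and Bhaskaran (2022). When random effects are crossed, the whole sample can form a single cluster, and that theory is unavailable.

Three examples show how this happens. In mating experiments such as the salamander study of McCullagh and Nelder (1989), an outcome depends on a female effect and a male effect, and each animal has few partners. In online ratings, an outcome depends on a customer and an item, and almost all pairs are unobserved (Ghosh, Hastie and Owen, 2022). In disease mapping, a few people are tested at each site, and a Gaussian field links the sites (Diggle, Tawn and Moyeed, 1998). In each case a typical random effect cannot be estimated accurately, however large the sample.

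Earlier work follows three lines. The first approximates the likelihood by expanding its integrand around the mode. With few observations per effect, the resulting bias need not vanish (Shun and McCullagh, 1995; Ogden, 2017). The second uses moments or composite likelihoods (Jiang, 1998; Bellio et al., 2025), which give consistency but discard information. The third studies the exact maximum likelihood estimator (MLE). Gaussian responses can be handled through explicit formulas (Miller, 1977; Lyu, Sisson and Welsh, 2024). For binary responses even consistency was open until Jiang (2013); see also Ekvall and Jones (2020). The closest result to ours is that of Jiang (2025), who obtained the limiting distribution through a second-order Laplace approximation. That argument needs a diverging number of observations on each level. The theory for hidden Markov models (Bickel, Ritov and Rydén, 1998) allows few observations per latent variable, but it relies on a time ordering. To our knowledge, the limiting distribution of the MLE in a general crossed design with boundedly many observations per level has remained unknown.

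We settle this problem for the logistic model. Our argument resembles one that Kong, Pan, Yu and Zhang (2026) use for group factor models, building on Wang (2022). They penalize the unidentified directions of a loss so that its Hessian becomes positive definite and nearly block diagonal, and they derive central limit theorems from the inverse of that Hessian. In a crossed model the loss in the random effects also has unidentified directions, and the Gaussian law supplies the penalty. Our setting differs in two ways. The integrand does not concentrate at its mode, so we use the penalized Hessian at every point. Its off-diagonal part is not small, so we replace near block diagonality by an $\ell^p$ bound with $p>2$.

This approach has three advantages. First, it concerns the global maximizer of the exact likelihood. Second, it needs no smallness condition on the variance components and no geometric condition on the design. Third, it applies to any latent Gaussian structure with suitably bounded row and column sums.

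Section 2 sets out the model. Section 3 states the results, and Section 4 discusses their limits. All proofs are in the Supplementary Material.

## 2 Model, Identification and Estimation

### 2.1 Logistic Mixed Model

Let $b(x)=\log(1+e^x)$ and let $h=b'$ be the logistic function. Given $z\sim N(0,I_q)$, the responses $y_1,\dots,y_N\in\{0,1\}$ are independent, with
$$
P_\theta(y_i=1\mid z)=h(\eta_i),\qquad \eta=a(\theta)+B(\theta)z. \tag{1}
$$
The parameter set $\Theta\subset\mathbb R^d$ is compact and convex, and the true value $\theta_0$ is interior. These are fixed, while $q$, $a$ and $B$ depend on $N$. Binomial responses are obtained by repeating rows.

The model with $K\ge2$ crossed factors has $\theta=(\beta,\sigma_1,\dots,\sigma_K)$ and
$$
a(\theta)=X\beta,\qquad B(\theta)=[\sigma_1Z_1,\dots,\sigma_KZ_K]. \tag{2}
$$
Each row of the $0$–$1$ matrix $Z_k$ contains a single one, which marks the level of factor $k$ for that observation.

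### 2.2 Identification Restrictions

Throughout, $C_0$ is a fixed large constant. For crossed designs we use the following restriction.

**Condition C.** The entries of $X$ are bounded by $C_0$, and $X^\top X\succeq (N/C_0)I$. On $\Theta$, each $\sigma_k$ lies in $[1/C_0,C_0]$. For each $k$, there are at least $N/C_0$ disjoint pairs of observations that share their level of factor $k$ and of no other factor.

The last requirement is mild. If $K=2$, every cell has at most one observation and every level has at least two, then pairing within levels gives at least $N/3$ pairs for each factor.

For spatial data we use a restriction stated in terms of the latent Gaussian model.

**Condition S.** The observations are grouped into sites of size between $2$ and $C_0$, and observations at one site share a row of $B(\theta)$. The covariance matrix $\Sigma(\theta)$ of the site effects has diagonal entries at least $1/C_0$. There is a graph on the sites, with degrees at most $C_0$, such that on $\Theta$
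$$
\|a(\theta)-a(\theta_0)\|^2+\sum_{m=m'\text{ or }m\sim m'}\{\Sigma_{mm'}(\theta)-\Sigma_{mm'}(\theta_0)\}^2\ge N\|\theta-\theta_0\|^2/C_0 .
$$

### 2.3 Maximum Likelihood Method

The log-likelihood is $\ell(\theta)=\log\int e^{-V(z)}dz-\frac q2\log 2\pi$, where
$$
V(z)=\sum_{i=1}^N\{b(\eta_i)-y_i\eta_i\}+\tfrac12\|z\|^2
$$
is a penalized loss in the random effects. Its Hessian is
$$
\nabla^2V(z)=I+B^\top W(z)B,\qquad W(z)=\operatorname{diag}\{h'(\eta_i)\}. \tag{3}
$$
In model (2) the matrix $B^\top WB$ is singular, because a constant can be moved from the effects of one factor to those of another. The penalty gives $\nabla^2V\succeq I$ at every $z$.

Let $\hat\theta$ be any global maximizer of $\ell$ on $\Theta$, and let $\mathcal I=-E_{\theta_0}\nabla^2\ell(\theta_0)$ be the Fisher information.

We use the following notation. The norm $\|\cdot\|$ is Euclidean or spectral, and $\|\cdot\|_p$ is the $\ell^p$ norm or the operator norm it induces. Thus $\|B\|_\infty$ and $\|B\|_1$ are the largest absolute row and column sums. The constants $c,C>0$ depend only on $C_0$, $\Theta$ and $d$. Limits are taken as $N\to\infty$ under $P_{\theta_0}$.

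## 3 Theoretical Results

### 3.1 Consistency of the estimated parameters

**Assumption 1.** The maps $a$ and $B$ are three times continuously differentiable near $\Theta$. For some $\Delta=\Delta_N\ge1$, all their partial derivatives of orders $0$ to $3$ satisfy, on $\Theta$,
$$
\|\partial a\|_\infty\le C_0,\qquad \|\partial B\|_\infty\le C_0,\qquad \|\partial B\|_1\le C_0\Delta .
$$

**Assumption 2.** There is a family $\mathcal S$ of subsets of $\{1,\dots,N\}$, each of size one or two, with every index in at most $C_0$ of them, that has the following property. With $y_S=\prod_{i\in S}y_i$ and $\pi_S(\theta)=E_\theta y_S$,
$$
\sum_{S\in\mathcal S}\{\pi_S(\theta)-\pi_S(\theta_0)\}^2\ge N\|\theta-\theta_0\|^2/C_0\qquad(\theta\in\Theta).
$$

Assumption 1 limits the total influence of one random effect. Assumption 2 says that first and second moments identify $\theta$, in the spirit of Jiang (1998, 2013). Both can be checked from the design.

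**Proposition 1.** *After enlarging $C_0$ if necessary, the following hold.*

*(i) In model (2), Condition C implies Assumptions 1 and 2, with $\Delta$ the largest number of observations on one level.*

*(ii) Under Assumption 1, Condition S implies Assumption 2.*

**Theorem 1.** *Under Assumptions 1 and 2,*
$$
c(N/\Delta)I\preceq\mathcal I\preceq CN\,I,\qquad \|\hat\theta-\theta_0\|=O_p(\Delta^{7/2}N^{-1/2}).
$$

When $\Delta$ is bounded, the MLE therefore converges at rate $\sqrt N$, and the information bound shows that this rate is optimal.

### 3.2 Asymptotic distribution of the estimated parameters

The limit theory needs one more assumption.

**Assumption 3.** Either

(a) $\Delta=o(\log N/\log\log N)$; or

(b) the model is (2) with $K=2$, Condition C holds, and $\Delta=o(N^{1/21})$.

To see the difficulty, let $\Delta$ be bounded. A quadratic expansion of $\ell$ requires its third derivative to be $o(N^{3/2})$. That derivative contains a third cumulant under the law proportional to $e^{-V}$. Positive definiteness of (3) alone bounds this cumulant by a multiple of $N^{3/2}$, which just fails.

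We show that the evolution generated by (3) also contracts in $\ell^p$ for some $p>2$. This lowers the bound to $N^{1+1/p}$, up to logarithms. The observed information is then close to a difference quotient of two scores, each of which concentrates. Normality follows because likelihood ratios have mean one.

**Theorem 2.** *Under Assumptions 1–3, put $\xi=\mathcal I^{-1/2}\nabla\ell(\theta_0)$ and $\hat J=-\nabla^2\ell(\hat\theta)$.*

*(i) We have $\xi\xrightarrow{d}N(0,I_d)$, and for each fixed $g\in\mathbb R^d$,*
$$
\ell(\theta_0+\mathcal I^{-1/2}g)-\ell(\theta_0)=g^\top\xi-\tfrac12\|g\|^2+o_p(1).
$$

*(ii) We have $\mathcal I^{1/2}(\hat\theta-\theta_0)=\xi+o_p(1)\xrightarrow{d}N(0,I_d)$.*

*(iii) We have $\mathcal I^{-1/2}\hat J\mathcal I^{-1/2}\xrightarrow{p}I_d$ and $2\{\ell(\hat\theta)-\ell(\theta_0)\}\xrightarrow{d}\chi^2_d$.*

**Remark 1.** Parts (i) and (ii) give local asymptotic normality and efficiency in the sense of Hájek and Le Cam. Parts (ii) and (iii) give
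$$
\frac{v^\top(\hat\theta-\theta_0)}{(v^\top\hat J^{-1}v)^{1/2}}\xrightarrow{d}N(0,1)
$$
for any nonzero deterministic $v=v_N$. The matrix $\mathcal I/N$ need not converge.

**Corollary 1.** *In model (2) under Condition C, the conclusions of Theorem 2 hold if each level carries $o(\log N/\log\log N)$ observations. If $K=2$, they hold if each level carries $o(N^{1/21})$ observations.*

**Corollary 2.** *Let the site effects be $\sigma(I-\rho G)^{-1}z$, where $\|G\|_1,\|G\|_\infty\le1$ and $\sup_\Theta|\rho|<1$. Let $a=X\beta$ with bounded covariates. Under Condition S, the conclusions of Theorem 2 hold.*

Corollary 1 follows from Proposition 1(i). Corollary 2 follows from Proposition 1(ii), since the Neumann series gives Assumption 1 with $\Delta=1$.

Jiang (2013) gives consistency without a limit law. Jiang (2025) gives a limit law when the random effects can be estimated consistently. Corollary 1 covers the case in which none of them can be. It does not contain the result of Jiang (2025), because a complete two-way table has $\Delta\ge\sqrt N$.

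### 3.3 Computational issues

Global maximization of $\ell$ can be avoided. Let $\tilde\theta$ minimize $\sum_{S\in\mathcal S}\{y_S-\pi_S(\theta)\}^2$ over $\Theta$. This criterion involves only one- and two-dimensional integrals. Then take one Newton step,
$$
\check\theta=\tilde\theta-\{\nabla^2\ell(\tilde\theta)\}^{-1}\nabla\ell(\tilde\theta).
$$

**Proposition 2.** *Under Assumptions 1 and 2 with $\Delta$ bounded, $\sqrt N(\check\theta-\hat\theta)\xrightarrow{p}0$.*

The two derivatives are moments of the law proportional to $e^{-V}$ at the single point $\tilde\theta$ (Louis, 1982). By (3), this law is strongly log-concave with condition number $O(\Delta)$, so Langevin samplers apply (Dalalyan, 2017). We do not analyze the Monte Carlo error.

## 4 Conclusion

The exact MLE in a sparse crossed logistic model obeys classical likelihood theory, even though the random effects cannot be recovered. The proof uses the penalized Hessian on the whole space of random effects, not only at the mode.

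We have treated only the logit link, with variance components bounded away from zero. Probit and Poisson losses have unbounded derivatives and need further arguments. The exponent $1/21$ is not optimized, and designs between our range and that of Jiang (2025) are not covered.

## Supplementary Material

### S.1 Standard tools

Call $Y$ *$s$-sub-Gaussian* if $Ee^{t(Y-EY)}\le e^{s^2t^2}$ for all real $t$. We use the following known facts.

**(F1)** If a law proportional to $e^{-V}$ has $\nabla^2V\succeq I$, then $\operatorname{Var}G\le E\|\nabla G\|^2$, and every $s$-Lipschitz function is $s$-sub-Gaussian (Brascamp and Lieb, 1976; Bakry, Gentil and Ledoux, 2014).

**(F2)** For such a law, let $P_t$ be the semigroup of the stationary diffusion $dz_t=-\nabla V(z_t)dt+\sqrt2\,dw_t$. Then
$$
\operatorname{Cov}(G,F)=\int_0^\infty E(\nabla G\cdot\nabla P_tF)\,dt
$$
for smooth $F,G$ with polynomially bounded gradients (Bakry, Gentil and Ledoux, 2014).

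**(F3)** For $f:\{0,1\}^N\to\mathbb R$, let $D_if$ be its value at $y_i=1$ minus its value at $y_i=0$, and put
$$
[f]^2=\max_y\sum_i(D_if(y))^2 .
$$
Under any product law, $f$ is $C[f]$-sub-Gaussian. This is Theorem 6.7 of Boucheron, Lugosi and Massart (2013), applied to $\pm f$.

**(F4)** Let $Y$ be a continuous centered process on $\Theta$ whose increments are $s\|\theta-\theta'\|$-sub-Gaussian. Then
$$
E\sup_{\|\theta-\theta_0\|\le r}|Y(\theta)-Y(\theta_0)|\le Csr .
$$
This is Dudley's entropy bound (Boucheron, Lugosi and Massart, 2013, Chapter 13).

### S.2 Moments and concentration

Fix $\theta\in\Theta$, $y\in\{0,1\}^N$ and a unit vector $u\in\mathbb R^d$. Dots denote derivatives in $\theta$ along $u$, with $z$ held fixed. Write $\langle\cdot\rangle$, $\operatorname{Var}$ and $\operatorname{Cov}$ for moments under the law proportional to $e^{-V}$. All bounds on these moments will be uniform in $\theta$, $y$ and $u$.

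By Assumption 1 and interpolation, $B$ and its derivatives satisfy
$$
\|B\|^2\le C\Delta,\qquad \|B\|_\infty\le C,\qquad \|B^\top\|_p\le C\Delta\quad(1\le p\le\infty).
$$
Abbreviate $h_i=h(\eta_i)$, and similarly for the derivatives of $h$, all of which are bounded. Let $\circ$ denote the entrywise product. Put
$$
F=-\dot V=\sum_i(y_i-h_i)\dot\eta_i .
$$
Differentiating under the integral gives
$$
\dot\ell=\langle F\rangle,\qquad
\dddot\ell=\langle\ddot F\rangle+3\operatorname{Cov}(F,\dot F)+\langle(F-\langle F\rangle)^3\rangle. \tag{4}
$$

**Lemma 1.** *Let $M(z)=1+\max_i|\dot\eta_i|$ and $L=\Delta+\log N$. Then $\langle\dot\eta_i^2\rangle\le C\Delta^2$ and $\langle M^4\rangle\le CL^4$. Moreover,*
$$
\operatorname{Var}F\le C\Delta^3N,\qquad |\langle\ddot F\rangle|+|\operatorname{Cov}(F,\dot F)|\le C\Delta^4N .
$$

*Proof.* Since $\langle\nabla V\rangle=0$, we have $\langle z\rangle=B^\top\langle y-h\rangle$. Hence $\|\langle z\rangle\|_\infty\le C\Delta$.

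Each of $\eta_i,\dot\eta_i,\ddot\eta_i,\dddot\eta_i$ is a $C$-Lipschitz affine function of $z$. It therefore has mean at most $C\Delta$ in absolute value, and it is $C$-sub-Gaussian by (F1). Its fourth moment is at most $C\Delta^4$. The maximal inequality for sub-Gaussian variables gives the bound on $M$.

Direct differentiation gives
$$
\begin{aligned}
\nabla F&=\dot B^\top(y-h)-B^\top(h'\circ\dot\eta),\\
\nabla\dot F&=\ddot B^\top(y-h)-2\dot B^\top(h'\circ\dot\eta)-B^\top(h'\circ\ddot\eta+h''\circ\dot\eta\circ\dot\eta),\\
\ddot F&=\sum_i\{(y_i-h_i)\dddot\eta_i-3h_i'\dot\eta_i\ddot\eta_i-h_i''\dot\eta_i^3\}.
\end{aligned}
$$
By (F1), $\operatorname{Var}F\le C\Delta^3N$ and $\operatorname{Var}\dot F\le C\Delta^5N$. Also $|\langle\ddot F\rangle|\le C\Delta^3N$. The Cauchy–Schwarz inequality bounds the covariance. ∎

**Lemma 2.** *Under any $P_\theta$, a function $f(y)$ is $C\Delta^{1/2}[f]$-sub-Gaussian.*

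*Proof.* Given $z$, the variable $f$ is $C[f]$-sub-Gaussian by (F3). The function $\bar f(z)=E_\theta(f\mid z)$ has gradient
$$
B^\top\big(h_i'\,E_\theta(D_if\mid z)\big)_{i\le N},
$$
whose norm is at most $C\Delta^{1/2}[f]$. Apply (F1) to $\bar f$ under the standard Gaussian law, and multiply the two exponential bounds. ∎

**Lemma 3.** *As a function of $y$, the score satisfies $[\dot\ell(\theta)]\le C\Delta^2N^{1/2}$. Consequently, under $P_{\theta_0}$ and for every $\theta,\theta'\in\Theta$:*

- *$\dot\ell(\theta)$ is $C\Delta^{5/2}N^{1/2}$-sub-Gaussian;*
- *$\ell(\theta)-\ell(\theta')$ is $C\Delta^{5/2}N^{1/2}\|\theta-\theta'\|$-sub-Gaussian.*

*Proof.* Flipping $y_i$ adds $s_i=1-2y_i$ to it. This changes $F$ to $F+s_i\dot\eta_i$ and reweights the law of $z$ by
$$
g_i=e^{s_i\eta_i}/\langle e^{s_i\eta_i}\rangle .
$$
Therefore
$$
s_iD_i\dot\ell=\operatorname{Cov}(F,g_i)+s_i\langle g_i\dot\eta_i\rangle .
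$$
By (F1) and Jensen's inequality, $\langle g_i^2\rangle\le C$. So the last term is at most $C\Delta$ in absolute value.

For a unit vector $v\in\mathbb R^N$, the gradient of $\sum_iv_ig_i$ is $B^\top(v_is_ig_i)_{i\le N}$. Hence $\operatorname{Var}(\sum_iv_ig_i)\le C\Delta$ by (F1). It follows that
$$
\sum_i\operatorname{Cov}(F,g_i)^2=\sup_{\|v\|=1}\operatorname{Cov}\Big(F,\sum_iv_ig_i\Big)^2\le C\Delta\operatorname{Var}F\le C\Delta^4N .
$$
This proves the first claim. Since $[\,\cdot\,]$ is a seminorm, integration along a segment bounds $[\ell(\theta)-\ell(\theta')]$. Now apply Lemma 2. ∎

### S.3 Proof of Theorem 1

We first derive a lower bound on the Kullback–Leibler divergence from concentration, as in Bobkov and Götze (1999). Put
$$
\delta_S=\pi_S(\theta_0)-\pi_S(\theta),\qquad f=\sum_S\delta_Sy_S .
$$
Then $E_{\theta_0}f-E_\theta f=\|\delta\|^2$, and
$$
[f]^2\le\sum_i\Big(\sum_{S\ni i}|\delta_S|\Big)^2\le2C_0\|\delta\|^2 .
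$$
The entropy inequality and Lemma 2 give, for every $t$,
$$
\mathrm{KL}(P_{\theta_0}\|P_\theta)\ge tE_{\theta_0}f-\log E_\theta e^{tf}\ge(t-C\Delta t^2)\|\delta\|^2 .
$$
Optimizing over $t$ and using Assumption 2,
$$
E_{\theta_0}\{\ell(\theta_0)-\ell(\theta)\}\ge c(N/\Delta)\|\theta-\theta_0\|^2. \tag{5}
$$

The left side of (5) has gradient zero and Hessian $\mathcal I$ at $\theta_0$. This proves the lower bound on $\mathcal I$. For the upper bound, the information in $y$ is at most that in $(y,z)$. Hence $u^\top\mathcal Iu\le\sum_iE(h_i'\dot\eta_i^2)\le CN$.

Let $Y(\theta)=\ell(\theta)-E_{\theta_0}\ell(\theta)$. Since $\ell(\hat\theta)\ge\ell(\theta_0)$, inequality (5) gives
$$
Y(\hat\theta)-Y(\theta_0)\ge c(N/\Delta)\|\hat\theta-\theta_0\|^2 .
$$
By Lemma 3, (F4) and Markov's inequality,
$$
P_{\theta_0}(r<\|\hat\theta-\theta_0\|\le2r)\le\frac{C\Delta^{5/2}N^{1/2}r}{(N/\Delta)r^2}=\frac{C\Delta^{7/2}}{rN^{1/2}} .
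$$
Summing over $r=2^jR\Delta^{7/2}N^{-1/2}$, $j\ge0$, gives a total of at most $C/R$. ∎

### S.4 The penalized Hessian and the third derivative

This section uses the representation of correlations due to Helffer and Sjöstrand (1994). The passage from $\ell^2$ to $\ell^p$ is an argument of the type introduced by Meyers (1963) and used in homogenization by Naddaf and Spencer (1998). The use of second derivatives in Lemma 5 follows the second-order Poincaré method of Chatterjee (2009).

Define $p\in(2,\infty]$ by
$$
\frac1p=\frac12-\frac1{4+C_0^2\Delta}\quad\text{under Assumption 3(a)},\qquad p=\infty\quad\text{under Assumption 3(b)} .
$$

**Lemma 4.** *Let $W_t$ be a continuous path of diagonal matrices with entries in $[0,1/4]$. For $t\ge s$, let $U_{s,t}$ solve*
$$
\partial_tU_{s,t}=-(I+B^\top W_tB)U_{s,t},\qquad U_{s,s}=I .
$$
*Then $\|U_{s,t}\|\le e^{-(t-s)}$ and $\|U_{s,t}^\top\|_p\le Ce^{-(t-s)/2}$.*

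*Proof.* The first bound holds because $I+B^\top W_tB\succeq I$. These matrices are symmetric, so $U_{s,t}^\top$ solves an equation of the same form with the path reversed. It is therefore enough to bound $\|U_{s,t}\|_p$ for every path. Write $\tau=t-s$.

*Case (a).* We have $\|B^\top W_tB\|_\infty\le\kappa:=C_0^2\Delta/4$. Gronwall's inequality gives $\|U_{s,t}\|_\infty\le e^{\kappa\tau}$. Put $\alpha=1/(2+2\kappa)$, so that $1/p=(1-\alpha)/2$. The Riesz–Thorin theorem gives
$$
\|U_{s,t}\|_p\le e^{-(1-\alpha)\tau+\alpha\kappa\tau}=e^{-\tau/2}.
$$

*Case (b).* Put $R=\operatorname{diag}(\sigma_1I,-\sigma_2I)$, so that $B=[Z_1,-Z_2]R$. Then $B^\top W_tB=R\mathcal L_tR$, where $\mathcal L_t$ is the weighted Laplacian of the bipartite design graph. The matrix $e^{\tau}RU_{s,t}R^{-1}$ solves the equation with generator $-R^2\mathcal L_t$. This generator has nonnegative off-diagonal entries and zero row sums, so the solution is a stochastic matrix. Hence
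$$
\|U_{s,t}\|_\infty\le\|R\|_\infty\|R^{-1}\|_\infty e^{-\tau}\le Ce^{-\tau}. \qquad ∎
$$

**Lemma 5.** *Put $T=L^6N^{1+1/p}$. Then $|\dddot\ell(\theta)|\le CT$ for all $\theta$, $y$ and $u$.*

*Proof.* By (4) and Lemma 1, only the third cumulant remains to be bounded. Let $\bar F=F-\langle F\rangle$ and $\Gamma_t=\nabla F\cdot\nabla P_tF$. Applying (F2) with $G=\bar F^2$, and then (F1),
$$
|\langle\bar F^3\rangle|=2\Big|\int_0^\infty\operatorname{Cov}(F,\Gamma_t)\,dt\Big|
\le2(\operatorname{Var}F)^{1/2}\int_0^\infty\langle\|\nabla\Gamma_t\|^2\rangle^{1/2}dt. \tag{6}
$$
The formula for $\nabla F$ gives
$$
\nabla^2F=-\dot B^\top WB-B^\top W\dot B-B^\top\operatorname{diag}(h''\circ\dot\eta)B .
$$
Hence, pointwise in $z$,
$$
\|\nabla F\|\le C(\Delta N)^{1/2}M,\qquad \|\nabla F\|_p\le C\Delta N^{1/p}M,\qquad \|\nabla^2F\|\le C\Delta M. \tag{7}
$$

The diffusion in (F2) has additive noise, and the derivatives of $V$ of order two and higher are bounded. So we may differentiate $z_t$ twice in $z_0$ along each path. By (3), the first derivative is $U_{0,t}$, with $W_t=W(z_t)$. By Duhamel's formula, the second derivative along unit vectors $v,v'$ is
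$$
\zeta_t=-\int_0^tU_{s,t}B^\top\{h''(\eta(z_s))\circ BU_{0,s}v\circ BU_{0,s}v'\}\,ds .
$$
Therefore
$$
\begin{aligned}
\nabla P_tF(z_0)&=E\{U_{0,t}^\top\nabla F(z_t)\},\\
v^\top\nabla^2P_tF(z_0)\,v'&=E\{(U_{0,t}v)^\top\nabla^2F(z_t)U_{0,t}v'+\nabla F(z_t)\cdot\zeta_t\},
\end{aligned}
$$
where $E$ averages over the Brownian path. The derivatives of $F$ grow at most linearly, which justifies differentiating under $E$.

By Lemma 4 and $\|B\|_\infty\le C$,
$$
\begin{aligned}
|\nabla F(z_t)\cdot\zeta_t|
&\le C\int_0^t\|BU_{s,t}^\top\nabla F(z_t)\|_\infty\,\|BU_{0,s}v\|\,\|BU_{0,s}v'\|\,ds\\
&\le C\Delta\|\nabla F(z_t)\|_p\int_0^te^{-(t-s)/2-2s}ds\\
&\le C\Delta e^{-t/2}\|\nabla F(z_t)\|_p .
\end{aligned}
$$
Together with (7), this yields
$$
\|\nabla P_tF\|\le Ce^{-t}(\Delta N)^{1/2}P_tM,\qquad
\|\nabla^2P_tF\|\le Ce^{-t/2}\Delta^2N^{1/p}P_tM .
$$
Since $\nabla\Gamma_t=\nabla^2F\,\nabla P_tF+\nabla^2P_tF\,\nabla F$, we obtain
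$$
\|\nabla\Gamma_t\|\le Ce^{-t/2}\Delta^{5/2}N^{1/2+1/p}\,M\,P_tM .
$$
The Cauchy–Schwarz inequality and stationarity give $\langle M^2(P_tM)^2\rangle\le\langle M^4\rangle\le CL^4$. Substituting in (6),
$$
|\langle\bar F^3\rangle|\le C\Delta^4L^2N^{1+1/p}\le CT. \qquad ∎
$$

By polarization, Lemma 5 implies
$$
\|\nabla^2\ell(\theta)-\nabla^2\ell(\theta')\|\le CT\|\theta-\theta'\|. \tag{8}
$$

### S.5 Proof of Theorem 2

Put $\omega=\Delta^{9/2}L^6N^{1/p-1/2}$. In case (a),
$$
\omega\le C(\log N)^{11}\exp\{-\log N/(4+C_0^2\Delta)\}\to0 .
$$
In case (b), $\omega\le L^{21/2}N^{-1/2}\to0$. In this section $E$ denotes $E_{\theta_0}$.

*Step 1: the observed information concentrates.* Take $t=(\Delta^{5/2}N^{1/2}/T)^{1/2}$. Since $t\le N^{-1/4}$, the point $\theta_0+tu$ lies in $\Theta$ for large $N$. By Lemma 5, for every $y$,
$$
\Big|\ddot\ell(\theta_0)-\frac{\dot\ell(\theta_0+tu)-\dot\ell(\theta_0)}{t}\Big|\le CTt .
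$$
By Lemma 3, the quotient is $C\Delta^{5/2}N^{1/2}t^{-1}$-sub-Gaussian. Our choice of $t$ gives
$$
Tt=\Delta^{5/2}N^{1/2}t^{-1}=\omega^{1/2}N/\Delta .
$$
Since $E\ddot\ell(\theta_0)=-u^\top\mathcal Iu$, it follows that
$$
(\Delta/N)\{\ddot\ell(\theta_0)+u^\top\mathcal Iu\}=Y_1+Y_2, \tag{9}
$$
where $Y_1$ is centered and $C\omega^{1/2}$-sub-Gaussian, and $|Y_2|\le C\omega^{1/2}$.

Finitely many directions $u$ determine a symmetric matrix, so
$$
(\Delta/N)\|\nabla^2\ell(\theta_0)+\mathcal I\|=o_p(1).
$$
Also $(\Delta/N)\,T\,\Delta^{7/2}N^{-1/2}=\omega$. By (8) and $\|\mathcal I^{-1}\|\le C\Delta/N$, for every fixed $R$,
$$
\sup_{\|\theta-\theta_0\|\le R\Delta^{7/2}N^{-1/2}}\big\|\mathcal I^{-1/2}\nabla^2\ell(\theta)\mathcal I^{-1/2}+I_d\big\|=o_p(1). \tag{10}
$$

*Step 2: the score is asymptotically normal.* The idea of deducing normality from the behavior of the observed information goes back to Le Cam and to Sweeting (1980). Fix $g\in\mathbb R^d$, and put
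$$
\delta=\mathcal I^{-1/2}g,\qquad Q=-\delta^\top\nabla^2\ell(\theta_0)\delta .
$$
Then $\|\delta\|^2=O(\Delta/N)$ and $EQ=\|g\|^2$. By (9), $Q\xrightarrow{p}\|g\|^2$, and for each fixed real $\lambda$,
$$
Ee^{\lambda Q}\to e^{\lambda\|g\|^2}. \tag{11}
$$
Since $T\|\delta\|^3=O(\omega)$, Lemma 5 gives, uniformly in $y$,
$$
\ell(\theta_0+\lambda\delta)-\ell(\theta_0)=\lambda g^\top\xi-\lambda^2Q/2+O(\omega).
$$
This proves the expansion in (i). The exponential of the left side has mean one, so
$$
E\exp(\lambda g^\top\xi-\lambda^2Q/2)\to1. \tag{12}
$$

Let $r>1$ and $1/r+1/r^*=1$. Hölder's inequality gives
$$
\begin{aligned}
Ee^{g^\top\xi}&\le\big(Ee^{rg^\top\xi-r^2Q/2}\big)^{1/r}\big(Ee^{rr^*Q/2}\big)^{1/r^*},\\
Ee^{g^\top\xi/r-Q/(2r^2)}&\le\big(Ee^{g^\top\xi}\big)^{1/r}\big(Ee^{-r^*Q/(2r^2)}\big)^{1/r^*}.
\end{aligned}
$$
By (11) and (12),
$$
e^{\|g\|^2/(2r)}\le\liminf Ee^{g^\top\xi}\le\limsup Ee^{g^\top\xi}\le e^{r\|g\|^2/2}.
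$$
Letting $r\downarrow1$ shows that $Ee^{g^\top\xi}\to e^{\|g\|^2/2}$ for every $g$. Hence $\xi\xrightarrow{d}N(0,I_d)$.

*Step 3: the estimator.* By Theorem 1, $\hat\theta$ lies in the ball in (10) with probability arbitrarily close to one when $R$ is large. The radius of that ball tends to zero, so $\hat\theta$ is then interior and $\nabla\ell(\hat\theta)=0$. Integrating the Hessian along the segment from $\theta_0$ to $\hat\theta$ and using (10),
$$
\xi=\{I_d+o_p(1)\}\,\mathcal I^{1/2}(\hat\theta-\theta_0).
$$
This proves (ii). The first claim of (iii) is (10) at $\hat\theta$. A second-order expansion at $\hat\theta$ gives $2\{\ell(\hat\theta)-\ell(\theta_0)\}=\|\xi\|^2+o_p(1)$, which proves the second. ∎

### S.6 Proof of Proposition 1

Let $\gamma,\gamma'$ be standard normal variables with correlation $r$. For $\pi\in(0,1)$ and $s>0$, define $m(\pi,s)$ by
$$
Eh\{m(\pi,s)+s\gamma\}=\pi .
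$$
This function is smooth by the implicit function theorem. Put
$$
\Psi(\pi,\pi',s,r)=E\big[h\{m(\pi,s)+s\gamma\}\,h\{m(\pi',s)+s\gamma'\}\big].
$$
We claim that $\partial_r\Psi>0$ and $\partial_s\Psi>0$ for $0<r\le1$.

Gaussian interpolation gives $\partial_r\Psi=s^2E(h'h')>0$, with $h'$ evaluated at the two arguments above.

The derivative $\partial_s\Psi$ is a sum of two terms of the form $E\{\psi(\gamma)\phi(\gamma)\}$, where
$$
\psi(x)=h'(m+sx)(\partial_sm+x),\qquad \phi(x)=E\big[h\{m(\pi',s)+s\gamma'\}\mid\gamma=x\big].
$$
Since $\pi$ is held fixed, $E\psi(\gamma)=0$. The function $\psi$ changes sign once, from negative to positive, at $x_0=-\partial_sm$. The function $\phi$ is strictly increasing because $r>0$. Hence
$$
E(\psi\phi)=E[\psi\{\phi-\phi(x_0)\}]>0,
$$
which proves the claim.

In both parts below, the arguments of $\Psi$ range over a fixed compact box with $r$ bounded away from zero. On that box both derivatives are at least $c$, and $m$ and $\Psi$ are Lipschitz. Write $\delta_S=\pi_S(\theta)-\pi_S(\theta_0)$.

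*Part (i).* Assumption 1 is immediate from (2). Let $\mathcal S$ consist of all singletons and the pairs in Condition C. Put $s^2=\sum_k\sigma_k^2$ and $r_k=\sigma_k^2/s^2$. A pair $\{i,j\}$ of type $k$ has $\pi_{\{i,j\}}=\Psi(\pi_i,\pi_j,s,r_k)$.

The differences $r_k-r_{0k}$ sum to zero. If $s\ge s_0$, choose $k$ to maximize $r_k-r_{0k}$, and otherwise choose it to minimize $r_k-r_{0k}$. Then $s-s_0$ and $r_k-r_{0k}$ do not have opposite signs, and
$$
|r_k-r_{0k}|\ge K^{-1}\max_l|r_l-r_{0l}| .
$$
Monotonicity of $\Psi$ now shows that every pair of type $k$ satisfies
$$
\|\sigma-\sigma_0\|\le C(|s-s_0|+|r_k-r_{0k}|)\le C(|\delta_{\{i,j\}}|+|\delta_i|+|\delta_j|).
$$
Squaring and summing over these disjoint pairs gives $N\|\sigma-\sigma_0\|^2\le C\sum_S\delta_S^2$.

Finally, $(X\beta)_i=m(\pi_i,s)$. Therefore
$$
\frac N{C_0}\|\beta-\beta_0\|^2\le\|X(\beta-\beta_0)\|^2\le C\sum_i\delta_i^2+CN\|\sigma-\sigma_0\|^2\le C\sum_S\delta_S^2 .
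$$

*Part (ii).* Let $\mathcal S$ consist of all singletons, one pair within each site, and one pair across each edge of the graph. Let $s$ be the standard deviation of the effect at a site.

The pair $\{i,j\}$ within that site has $\pi_{\{i,j\}}=\Psi(\pi_i,\pi_j,s,1)$. Hence
$$
|s-s_0|\le C(|\delta_{\{i,j\}}|+|\delta_i|+|\delta_j|).
$$
For each observation $l$ at the site, $a_l=m(\pi_l,s)$, so
$$
|a_l(\theta)-a_l(\theta_0)|\le C(|\delta_l|+|s-s_0|).
$$

For a pair across an edge, the moment $Eh(a_i+s\gamma)h(a_j+s'\gamma')$ is Lipschitz in $(a_i,a_j,s,s')$. Its derivative in $r\in[-1,1]$ is $ss'E(h'h')\ge c$. So the change in the covariance across the edge is at most a constant times the sum of $|\delta_{\{i,j\}}|$ and the changes in $a_i,a_j,s,s'$.

Each $\delta_S$ is used a bounded number of times. The left side of the inequality in Condition S is therefore at most $C\sum_S\delta_S^2$. ∎

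### S.7 Proof of Proposition 2

The moment criterion at $\theta$, minus its value at $\theta_0$, equals
$$
\|\pi(\theta)-\pi(\theta_0)\|^2-2\sum_S\{y_S-\pi_S(\theta_0)\}\{\pi_S(\theta)-\pi_S(\theta_0)\}.
$$
The first term is at least $N\|\theta-\theta_0\|^2/C_0$. Each $\pi_S$ is $C$-Lipschitz by Assumption 1, and $|\mathcal S|\le C_0N$. By Lemma 2, the second term is a centered process with $CN^{1/2}\|\theta-\theta'\|$-sub-Gaussian increments. The dyadic argument of Section S.3 gives $\tilde\theta-\theta_0=O_p(N^{-1/2})$.

With probability tending to one, $\nabla\ell(\tilde\theta)=\bar H(\tilde\theta-\hat\theta)$, where $\bar H$ is the average of $\nabla^2\ell$ on the segment between the two estimators. Then
$$
\check\theta-\hat\theta=\big[I-\{\nabla^2\ell(\tilde\theta)\}^{-1}\bar H\big](\tilde\theta-\hat\theta).
$$
The eigenvalues of $\mathcal I/N$ are bounded above and below by Theorem 1, so (10) shows that the bracket is $o_p(1)$. ∎
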